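# The Painlevé property of the Kadomtsev–Petviashvili and Zakharov–Shabat equations, and the convergence of tau-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every local holomorphic solution of the KP equation has the form $2\partial_x^2\log\tau$, where $\tau$ is entire in $x$ of order at most 4. Thus the KP equation has the Painlevé property, with no boundary or spectral assumptions. We obtain this property for all nondegenerate scalar and matrix Zakharov–Shabat equations in $2+1$ dimensions, including the Davey–Stewartson and $N$-wave systems. The estimates give the exact growth order for the first Painlevé hierarchy. They also show that a formal tau-function which converges near the origin in the first $n$ times is entire in the first $n-2$ of them.

## 1 Introduction

Tau-functions connect soliton theory with special functions, matrix models and enumerative geometry. In the theory of the Kyoto school [1, 2] a tau-function is a formal series of Schur functions, and $u=2\partial_x^2\log\tau$ is a formal solution of the Kadomtsev–Petviashvili (KP) equation
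$$(4u_t-u_{xxx}-6uu_x)_x=3u_{yy}.\tag{1}$$
Orlov and Scherbin [3] showed that multivariate hypergeometric series are such tau-functions. They left aside the convergence of their series and proposed to study the corresponding solutions. Both matters lead to one question: what are the analytic properties of an arbitrary holomorphic solution of (1)?

The expected answer is the Painlevé conjecture. It was stated by Ablowitz, Ramani and Segur [4] for reductions to ordinary differential equations, and by Weiss, Tabor and Carnevale [5] for the soliton equations themselves. In the formulation of Ward [6] it says that solutions have only poles along non-characteristic hypersurfaces. The test of [5] produces Laurent series solutions, but it cannot exclude essential singularities or natural boundaries. Meromorphy is known for solutions given in advance by an integral equation [4, 7], by a Segal–Wilson plane [8] or by monodromy data [9], and for the self-dual gauge fields [6].

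The closest earlier work is that of Domrin [10, 11]. He proved that all local holomorphic solutions of KdV, of the nonlinear Schrödinger equation and of related equations in $1+1$ dimensions are globally meromorphic in $x$. Applications to Painlevé hierarchies are in [12]. As far as we know, there was no such theorem for the KP or Davey–Stewartson equations.

In the present paper we prove the conjecture for the KP equation, and for all Zakharov–Shabat equations [13] whose leading coefficients satisfy an explicit nondegeneracy condition (Theorems 1, 2 and Corollary 1). For scalar operators the condition says that their orders are coprime, and it is necessary. We also bound the growth of the tau-function. The bound is sharp for KP and KdV, and it gives the growth order conjectured by Shimomura [14] for the first Painlevé hierarchy. Finally we return to the series of [3] and show that local convergence of KP and Toda tau-functions implies global convergence (Theorem 3 and Corollary 2).

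From Domrin we take the idea that holomorphy in time improves the Gevrey class of the formal Baker–Akhiezer function. The use of Fredholm theory to obtain meromorphy goes back to [4, 7]. In $2+1$ dimensions the spectral parameter in the Lax matrices becomes the operator $\partial_y$, and this is the main difficulty. We overcome it with a Banach space on which the whole time equation is a small perturbation of a constant matrix. The Riesz projector of this operator then selects a Baker–Akhiezer function with the required estimates. Our norms are in the spirit of those of Boutet de Monvel and Krée [15].

## 2 Notations

All variables are complex, and $\partial=\partial_x$. Consider operators
$$B=b\,\partial^m+\sum_{i<m}u_i\partial^i,\qquad C=c\,\partial^n+\sum_{i<n}v_i\partial^i,\qquad 1\le m\le n,\tag{2}$$
whose coefficients are $N\times N$ matrices depending on $x,y,t$. The Zakharov–Shabat equation is
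$$[\partial_y-B,\ \partial_t-C]=0.\tag{3}$$
We always assume the following.

- The matrix $b=\mathrm{diag}(b_1,\dots,b_N)$ is constant.
- The matrix $c=\mathrm{diag}(c_1,\dots,c_N)$ depends only on $y,t$, and is constant if $m=1$.
- $(u_{m-1})_{aa'}=0$ whenever $b_a=b_{a'}$.

The last assumption is the usual choice of gauge. Without it, conjugation by a function would create arbitrary singularities.

We call the pair $B,C$ **nondegenerate** if $b$ is invertible and, at each point, for all $a,a'$ and all $\zeta$ with $b_{a'}\zeta^m=b_a$,
$$c_{a'}\zeta^n=c_a\iff \zeta=1.\tag{4}$$
For $N=1$ and $bc\ne0$ this means $\gcd(m,n)=1$.

Now we recall some facts about Schur functions [16]. Put $\mathbf t=(t_1,t_2,\dots)$, $\xi(\mathbf t,k)=\sum t_jk^j$, $e^{\xi(\mathbf t,k)}=\sum p_j(\mathbf t)k^j$ and $s_\lambda=\det(p_{\lambda_i-i+j})$. In the Frobenius notation $\lambda=(i_1,\dots,i_d\,|\,j_1,\dots,j_d)$ one has
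$$s_\lambda=\det\big(s_{(i_\mu|j_\nu)}\big),\qquad \sum_{i,j\ge0}(-1)^js_{(i|j)}(\mathbf t)\,k^il^j=\frac{e^{\xi(\mathbf t,k)-\xi(\mathbf t,l)}-1}{k-l}.\tag{5}$$

An array $(A_{ij})_{i,j\ge0}$ of *affine coordinates* defines the space $\mathcal W$ spanned by
$$e_i=k^i+\sum_{j\ge0}A_{ij}k^{-j-1},\qquad i\ge0,\tag{6}$$
and the series
$$\tau_A(\mathbf t)=\sum_\lambda\det\big((-1)^{j_\nu+1}A_{i_\mu j_\nu}\big)\,s_\lambda(\mathbf t).\tag{7}$$
These series are exactly the formal KP tau-functions with $\tau(0)=1$. Let $x=t_1$ and $\tilde\partial=(\partial_{t_1},\frac12\partial_{t_2},\dots)$.

**Lemma 1** [1, 2, 17]. *Put $w_j=p_j(-\tilde\partial)\tau_A/\tau_A$, $w=\sum_{j\ge 0} w_jk^{-j}$, $S=\sum_{j\ge 0} w_j\partial^{-j}$ and $B_j=(S\partial^jS^{-1})_+$. Then all Taylor coefficients in $\mathbf t$ of $we^{\xi(\mathbf t,k)}$ lie in $\mathcal W$, and $\partial_{t_j}S=B_jS-S\partial^j$. In particular the operators $\partial_{t_j}-B_j$, $j\ge2$, commute.*

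These are polynomial identities in the $A_{ij}$, so they hold over any commutative $\mathbb C$-algebra. The first property determines $w=1+O(k^{-1})$ uniquely, also when some times are set to zero. Indeed, the lowest Taylor coefficient of the difference of two solutions would lie in $\mathcal W$ and have no polynomial part.

The hypergeometric tau-function of [3],
$$\tau_r(\mathbf t,\mathbf t^*)=\sum_\lambda s_\lambda(\mathbf t)s_\lambda(\mathbf t^*)\prod_{(i,j)\in\lambda}r(j-i),\tag{8}$$
corresponds to $A_{ij}=(-1)^{j+1}r(-j)\cdots r(i)\,s_{(i|j)}(\mathbf t^*)$.

The letter $M$ denotes constants which may depend on the solution and may change from line to line.

## 3 Tau-functions of holomorphic solutions

### 3.1 The Baker–Akhiezer function

In Sections 3.1 and 3.2, $B,C$ is a nondegenerate solution of (3), holomorphic in a neighbourhood of
$$\{x=0,\ |y|\le2\rho,\ |t|\le2\rho\}.\tag{9}$$

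Let $\mathcal D$ be the ring of differential operators in $x,y$ with holomorphic matrix coefficients. Since $b$ is invertible, each element of $\mathcal D$ is congruent, modulo the left ideal $\mathcal D(\partial_y-B)$, to exactly one operator $\sum_{j<m}P_j\partial^j$ in which the $P_j$ involve no derivative other than $\partial_y$. Define block matrices $U,V$ of such operators by
$$\partial^{i+1}\equiv\sum_jU_{ij}\partial^j,\qquad \partial^iC\equiv\sum_jV_{ij}\partial^j,\qquad 0\le i,j<m.$$

**Lemma 2.** $[\partial_x-U,\ \partial_t-V]=0$.

*Proof.* Equation (3) reads $-B_t+(\partial_y-B)C=C(\partial_y-B)$. Hence the map $P\mapsto P_t+PC$ preserves the left ideal. It commutes with left multiplication by $\partial$. Apply these two maps, in both orders, to the column $(1,\partial,\dots,\partial^{m-1})$. Uniqueness of the remainder gives $U_t+UV=V_x+VU$. ∎

Fix an index $a$, and put $h=k^{-1}$ and $\eta=h^m\partial_y$. Replace $\partial_y$ by $\partial_y+b_ak^m$ in $U$ and $V$, and then set
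$$\mathcal U_{ij}=h^{1+i-j}U_{ij},\qquad \mathcal V_{ij}=h^{n+i-j}V_{ij}-\delta_{ij}h^n\partial_t,\qquad \nabla=\partial_x-h^{-1}(\mathcal U-1).$$
Up to scalar factors these changes are conjugations, so Lemma 2 gives $[\nabla,\mathcal V]=0$. For $W=(W_0,\dots,W_{m-1})$, the equation $\nabla W=0$ means that $W_i=(1+h\partial)^iW_0$ and that $\psi=W_0e^{kx}$ solves
$$B\psi=\psi_y+b_ak^m\psi.\tag{10}$$

Give $\partial$ weight 1 and $\partial_y$ weight $m$. Reduction modulo the ideal does not raise the weight, and in top weight it replaces $\partial^m$ by $b^{-1}\partial_y$. Therefore
$$\mathcal U=Z(b_a+\eta)+h\,\mathcal U',\qquad \mathcal V=c\,Z(b_a+\eta)^n-h^n\partial_t+h\,\mathcal V'.\tag{11}$$
Here $\mathcal U',\mathcal V'$ are polynomials in $h,\eta$ with holomorphic coefficients, and
$$Z(z)(W_0,\dots,W_{m-1})=(W_1,\dots,W_{m-1},\,zb^{-1}W_0).$$
The matrices $Z=Z(b_a)$ and $c$ have a constant common eigenbasis. The joint eigenvalues are $(\zeta,c_{a'})$ with $b_{a'}\zeta^m=b_a$. By (4), the spectral projector $\Pi_0$ of $\mathcal V_0=c(0)Z^n$ for the eigenvalue $c_a(0)$ is also the spectral projector of $Z$ for the eigenvalue 1.

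For a matrix series $f=\sum f_{\alpha\beta}y^\alpha t^\beta$ and an integer $d\ge0$ put
$$|f|_d=\sum_{\alpha,\beta}\|f_{\alpha\beta}\|\,\rho^{\alpha+\beta}\frac{\alpha!\,\beta!}{\big((d+m\alpha+m\beta)!\big)^{1/m}}.$$

**Proposition 1.** *There is $\theta\in(0,1]$, depending only on $b,c(0),m,n$, with the following property. Put $\varepsilon=(\theta\rho)^{1/m}$, and if $c$ is not constant assume that $\rho$ is small. Then there is a series $w=I+\sum_{j\ge1}w_jh^j$, with matrix coefficients over $\mathbb C[[x,y,t]]$, such that $\psi=we^{kx}$ solves*
$$B\psi=\psi_y+k^m\psi\, b,\tag{12}$$
*and the series $(1+h\partial)^iw|_{x=0}=\sum_dW_{id}h^d$ satisfy*
$$\sum_d\varepsilon^d|W_{id}|_d<\infty,\qquad 0\le i<m.\tag{13}$$

*Proof.* We construct the $a$-th column of $w$.

*The Banach space.* Let $\mathcal R=\mathbb C[[h,x,y,t]]^{mN}$. Let $E\subset\mathcal R$ be the weighted $\ell^1$ space in which
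$$\|h^jx^\gamma y^\alpha t^\beta\|=(2\varepsilon)^j\delta^\gamma(2\rho)^{\alpha+\beta}\frac{\alpha!\,\beta!\,\gamma!}{\big((D+d_0)!\big)^{1/m}},\qquad D=j+m(\alpha+\beta+\gamma).$$
The integer $d_0$ and the number $\delta>0$ will be chosen below. Inspection of monomials gives the operator norms
$$\|x\|\le\delta,\qquad \|y\|,\|t\|\le2\rho,\qquad \|h\|\le\frac{2\varepsilon}{(d_0+1)^{1/m}},\qquad \|h^m\partial_y\|,\|h^m\partial_t\|\le2^{m-1}\theta.\tag{14}$$
In the same way, the operator $h^{-1}\int_0^x dx$ has norm at most $\delta/(2\varepsilon)$ on $E\cap h\mathcal R$. Fix $\delta_0$ such that the coefficients of $B,C$ are holomorphic near $|x|\le\delta_0$, $|y|,|t|\le2\rho$. By (14), the holomorphic coefficients in (11) act on $E$ with bounds independent of $d_0$ and of $\delta\le\delta_0$.

*The projector.* Let $\Gamma$ be a circle about $c_a(0)$ which leaves the other eigenvalues of $\mathcal V_0$ outside. Let $R_0=\max_{z\in\Gamma}\|(z-\mathcal V_0)^{-1}\|$. By (11) and (14) we can achieve
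$$\|\mathcal V-\mathcal V_0\|\le 1/(2R_0)\quad\text{for all }\delta\le\delta_0$$
by three successive choices. First take $\theta$ small, depending only on $b,c(0),m,n$. Next, if $c$ is not constant, take $\rho$ small. Finally take $d_0$ large, so that $\|h\|\le1$ and $h\mathcal V'$ is small. The size of the lower coefficients of $B,C$ enters only the last choice.

The Neumann series now shows that
$$\Pi=\frac1{2\pi i}\oint_\Gamma(z-\mathcal V)^{-1}dz$$
is a projector on $E$, bounded uniformly in $\delta\le\delta_0$.

The same series defines $\Pi$ on all of $\mathcal R$. Indeed, if $h$ has degree 2 and $x,y,t$ have degree 1, then $\mathcal V-\mathcal V_0$ raises the degree. On $\mathcal R$ the operators $h$, $x$ and $h\nabla$ commute with $\mathcal V$, and hence with $\Pi$. Modulo $h$ we have $\mathcal U\equiv Z$ and $\Pi\equiv\Pi_0$. Thus
$$(\mathcal U-1)\Pi\,\mathcal R\subset h\mathcal R,$$
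and $\nabla$ maps $\Pi\mathcal R$ to itself.

*The solution.* Let $\mathbf e$ be the constant vector all of whose $m$ blocks equal the $a$-th unit vector. Put
$$W=\sum_{l\ge0}\frac{(-x)^l}{l!}\nabla^l\,\Pi\mathbf e\ \in\ \Pi\mathcal R.$$
Since $[\nabla,x]=1$, we have $\nabla W=0$. Since $W=\Pi W$, this gives
$$W=(\Pi\mathbf e)|_{x=0}+\mathcal I\,W,\qquad \mathcal I=h^{-1}\!\int_0^x dx\ (\mathcal U-1)\Pi.$$
The operator $\mathcal I$ raises the order in $x$, so $W=\sum_l\mathcal I^l\big((\Pi\mathbf e)|_{x=0}\big)$. For small $\delta$ the norm of $\mathcal I$ on $E$ is less than 1. Hence $W\in E$. For $\gamma=0$ we have $((D+d_0)!/D!)^{1/m}\le M2^{j+\alpha+\beta}$, and (13) follows.

*The leading term.* Write $W_0=f_0+f_1h+\cdots$. Because $\Pi\equiv\Pi_0$ modulo $h$, we have $bf_0=b_af_0$, and $f_0$ is the $a$-th unit vector at $x=0$. The coefficient of $k^{m-1}$ in (10) is
$$(b-b_a)f_1+mb_a\partial_xf_0+u_{m-1}f_0=\delta_{m1}\,\partial_yf_0.$$
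Project this to the $b_a$-eigenspace of $b$. By the choice of gauge we get $mb_a\partial_xf_0=\delta_{m1}\partial_yf_0$. Together with the value at $x=0$, this shows that $f_0$ is constant. So the columns $W_0$, for $a=1,\dots,N$, form the required matrix $w$. ∎

### 3.2 Affine coordinates

Let $\mathcal W$ be the left module over the matrices with entries in $\mathbb C[[y,t]]$ spanned by the series $\partial^i\psi|_{x=0}=k^iI+\cdots$, $i\ge0$. It has a unique basis of the form (6), with matrices $A_{ij}(y,t)$. An element of $\mathcal W$ is determined by its polynomial part.

**Proposition 2.** *The $A_{ij}$ are holomorphic for $|y|,|t|<\rho/(2m+3)$, and there*
$$\|A_{ij}\|\le M(\Lambda/\varepsilon)^{i+j}(i!\,j!)^{1/m},\tag{15}$$
*where $\Lambda$ depends only on $b$ and $m$.*

*Proof.* By (12), $\mathcal W$ is stable under $f\mapsto f_y+k^mfb$. Comparison of polynomial parts gives
$$\partial_ye_i+k^me_ib=b\,e_{i+m}+\sum_{l<m}A_{i,m-1-l}\,b\,e_l.$$
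The negative powers of $k$ then give a Riccati system (compare [17]):
$$b\,A_{i+m,j}=A_{i,j+m}\,b+\partial_yA_{ij}-\sum_{l<m}A_{i,m-1-l}\,b\,A_{lj}.\tag{16}$$
Once the first $m$ rows of $A$ are known, this recursion is linear.

Our norms satisfy
$$|f_y|_{d+m}\le\rho^{-1}|f|_d,\qquad |fg|_{d+d'}\le\binom{d+d'}{d}^{-1/m}|f|_d\,|g|_{d'}.\tag{17}$$
The first inequality is immediate. The second follows from Vandermonde's identity, which gives
$$\binom{d+d'}{d}\binom{\alpha+\alpha'}{\alpha}^m\binom{\beta+\beta'}{\beta}^m\le\binom{D+D'}{D}$$
for $D=d+m\alpha+m\beta$ and $D'=d'+m\alpha'+m\beta'$.

Put $\sigma_i=\sup_j\varepsilon^{i+j+1}|A_{ij}|_{i+j+1}$. For $l<m$ we have
$$h^le_l=\sum_dW_{ld}h^d-\sum_{i<l}\big(W_{l,l-i}h^{l-i}\big)\big(h^ie_i\big).$$
The norm in (13) is submultiplicative by (17). So $\sigma_0,\dots,\sigma_{m-1}$ are finite, by induction on $l$.

Now apply (17) to (16). In each product the binomial coefficient is at least $i+1$. Since $\varepsilon^m\le\rho$, we obtain
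$$\sigma_{i+m}\le\Big(\|b^{-1}\|\,\|b\|+\|b^{-1}\|+M(i+1)^{-1/m}\Big)\sigma_i.$$
Hence $\sigma_i\le M\Lambda_0^i$, where $\Lambda_0=\|b^{-1}\|(\|b\|+1)+1$.

Finally, for $D=i+j+1+m\alpha+m\beta$ the multinomial theorem gives
$$D!\le(2m+3)^D\,i!\,j!\,(\alpha!\,\beta!)^m.$$
So for $|y|,|t|\le\rho/(2m+3)$ the Taylor series of $A_{ij}$ converges absolutely, and its sum has norm at most $(2m+3)^{(i+j+1)/m}(i!j!)^{1/m}|A_{ij}|_{i+j+1}$. This is (15). ∎

### 3.3 Zakharov–Shabat dressing and the Painlevé property

We now show that every holomorphic solution comes from an equation of Gelfand–Levitan type with a holomorphic kernel.

**Theorem 1.** *Let $B,C$ be a nondegenerate solution of (3).*

(i) *Let $m\ge2$, and let the coefficients be holomorphic near $\{x_0\}\times\Omega$, where $\Omega\subset\mathbb C^2$ is a domain. Then they extend meromorphically to $\mathbb C\times\Omega$. Locally over $\Omega$ their poles lie in the zero set of a holomorphic function $\tau$, entire in $x$, with $\tau|_{x=x_0}=1$ and*
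$$\log|\tau|\le M\big(1+|x|^{2m/(m-1)}\big).\tag{18}$$
*If $N=1$ and $b=1$, then $u_{m-2}=m\,\partial_x^2\log\tau$.*

(ii) *Let $m=1$. There is $\kappa>0$, depending only on $b,c,n$, such that coefficients holomorphic near the set (9) extend meromorphically to $|x|,|y|,|t|<\kappa\rho$.*

*Proof.* In (i) it is enough to work over a small neighbourhood of each point of $\Omega$, because meromorphic extensions are unique. So after a translation Propositions 1 and 2 apply in both cases.

*The integral equation.* We omit the arguments $y,t$ and put
$$F(x,z)=\sum_{i,j}A_{ij}\frac{x^i(-z)^j}{i!\,j!},\qquad K(x,z)=\sum_{j\ge0}w_{j+1}(x)\frac{(x-z)^j}{j!}.$$
By (15), $F$ is holomorphic for $|y|,|t|<\rho/(2m+3)$ and $x,z\in\Delta$. Here $\Delta=\mathbb C$ if $m\ge2$. If $m=1$, then $\Delta$ is the disc of radius $\theta\rho/\Lambda$. For the moment $K$ is a formal series.

Expand $\psi=we^{kx}$ in powers of $x$ and split it into nonnegative and negative powers of $k$. Then
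$$\psi_+=e^{kx}I+\int_0^xK(x,x')e^{kx'}dx',$$
and the substitution $k^{-j-1}\mapsto(-z)^j/j!$ sends $\psi_-$ to $K(x,z)$. Both facts are checked on the single term $k^{-j-1}e^{kx}$.

All Taylor coefficients of $\psi$ in $x$ lie in $\mathcal W$. So $\psi_-$ is obtained from $\psi_+$ by replacing $k^i$ with $\sum_jA_{ij}k^{-j-1}$. Therefore
$$K(x,z)=F(x,z)+\int_0^xK(x,x')F(x',z)\,dx'.\tag{19}$$
The integral raises the order in $x$, so (19) has only one formal solution.

Let $T_x$ be the operator on $L^2([0,1],\mathbb C^N)$ with kernel $xF(xs,xs')$, and put
$$\tau=\det(1-T_x).\tag{20}$$
Fredholm's series converge locally uniformly in the parameters. Hence $\tau$ is holomorphic for $x\in\Delta$, it equals 1 at $x=0$, and (19) has a solution whose product with $\tau$ is holomorphic for $x,z\in\Delta$. By uniqueness, $K$ is the Taylor series of this solution. Since $w_{j+1}=(-\partial_z)^jK|_{z=x}$, all the functions $\tau w_j$ are holomorphic for $x\in\Delta$.

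*The operators.* Let $S=I+\sum w_j\partial^{-j}$. Equation (12) says that $S^{-1}(\partial_y-B)S=\partial_y-b\partial^m$. So $B=(Sb\,\partial^mS^{-1})_+$ extends meromorphically.

Next write $S^{-1}(\partial_t-C)S=\partial_t-\tilde C$, where $\tilde C=\sum_{i\le n}\tilde c_i\partial^i$. The $\tilde c_i$ are holomorphic near $x=0$ for $|y|,|t|<\rho/(2m+3)$. By (3),
$$\tilde C_y=[b\,\partial^m,\tilde C].$$
If $b_a\ne b_{a'}$, the top-order term shows that $\tilde C_{aa'}=0$. For the remaining entries there are two cases.

- If $m\ge2$, the equation expresses $\partial_x\tilde c_i$ linearly through derivatives of the $\tilde c_l$ with $l>i$. By descending induction every $\tilde c_i$ is a polynomial in $x$.
- If $m=1$, the entries are functions of $y+x/b_a$ and $t$. They extend holomorphically to $|x|,|y|,|t|<\kappa\rho$ for a suitable $\kappa\le\theta/\Lambda$, depending only on $b,c,n$.

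In both cases $C=S\tilde CS^{-1}+S_tS^{-1}$ extends as claimed.

*The tau-function.* Let $m\ge2$. By (15),
$$\|F(x,z)\|\le\exp M\big(1+|x|^{m/(m-1)}+|z|^{m/(m-1)}\big).$$
Cauchy's estimate on $|s|=2$ bounds the coefficient of $s^i$ in $xF(xs,xs')$ by $2^{-i}e^R$, where $R=M(1+|x|^{m/(m-1)})$. Truncation in $s$ shows that the singular value of $T_x$ with number $Ni+1$ is at most $2^{1-i}e^R$. Weyl's inequality [18] bounds $|\det(1-T_x)|$ by the product of $1+s$ over all singular values $s$. Hence
$$\log|\tau|\le N\sum_{i\ge0}\log(1+2^{1-i}e^R)\le MR^2,$$
which is (18).

For small $x$, differentiate $\log\tau=-\sum_l\operatorname{tr}(T_x^l)/l$ and compare with the iterative solution of (19). This gives $\partial_x\log\tau=-\operatorname{tr}K(x,x)=-\operatorname{tr}w_1$. If $N=1$ and $b=1$, then $u_{m-2}=-m\,\partial_xw_1$, and the last assertion follows. ∎

**Theorem 2.** *Let $u$ be a holomorphic solution of the KP equation (1) near $\{x_0\}\times\Omega$. Then $u=2\partial_x^2\log\tau$, where $\tau$ is holomorphic on $\mathbb C\times\Omega$ and $\log|\tau|\le M(1+|x|^4)$ locally uniformly over $\Omega$.*

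*Proof.* By (1) there is locally a function $v$ with $v_x=u_y$ and $3v_y=4u_t-u_{xxx}-6uu_x$. Then
$$B=\partial^2+u,\qquad C=\partial^3+\tfrac32u\,\partial+\tfrac34(u_x+v)$$
solve (3), and Theorem 1(i) applies. Multiply each local $\tau$ by a factor $e^{(x-x_0)g(y,t)}$ so that $\tau_x=0$ at $x=x_0$. The resulting functions are determined by $u$, so they glue. ∎

Call a covector $dx+\mu\,dy+\nu\,dt$ **non-characteristic** in either of two cases: $m\ge2$ and the pair $B,C$ is nondegenerate, or $m=1$ and the pair $B-\mu\partial$, $C-\nu\partial$ is nondegenerate. For (1), whose principal part is $\partial_x^4$, this is the usual notion.

**Corollary 1 (Painlevé property).** *Let a solution of (3) be holomorphic in a domain $G$ whose boundary is $C^1$ near a point $P$. If the complex tangent plane at $P$ is the kernel of a non-characteristic covector, then the solution extends meromorphically to a neighbourhood of $P$.*

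*In particular, let a possibly multivalued solution be holomorphic off a smooth non-characteristic complex hypersurface. Then near each point of the hypersurface every branch is single-valued and meromorphic.*

*Proof.* If $m\ge2$, the $x$-line through $P$ enters $G$, and Theorem 1(i) applies.

If $m=1$, move $P$ to the origin and take $x+\mu y+\nu t$ as the new $x$. This replaces $B,C$ by $B-\mu\partial$, $C-\nu\partial$. Choose $x_0$ in the inner normal direction with $|x_0|=\kappa\rho/2$. For small $\rho$ the bidisc $\{x=x_0,\ |y|,|t|\le2\rho\}$ lies in $G$. The polydisc of Theorem 1(ii) about $(x_0,0,0)$ then contains $P$.

For a hypersurface $\phi=0$, apply this to each branch on $\operatorname{Re}\phi<0$. ∎

**Remark 1.** The results are sharp in three respects.

1. The solution $u=-x^2/(2y^2)$ of (1) has $\tau=\exp(-x^4/(48y^2))$. So the exponent 4 cannot be lowered.
2. By the Cauchy–Kovalevskaya theorem, $u,u_x,u_{xx},u_{xxx}$ at $x=x_0$ may be arbitrary holomorphic functions on $\Omega$. So in general there is no extension in $y,t$. Theorem 2 says that this Cauchy problem always has a meromorphic solution on all of $\mathbb C\times\Omega$.
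3. If $d=\gcd(m,n)>1$, then $B=L^{m/d}$ and $C=L^{n/d}$ solve (3) for $L=\partial^d+f(x)$ with arbitrary $f$. So for monic scalar operators the Painlevé property holds if and only if the orders are coprime.

### 3.4 Examples

**Example 1. Gelfand–Dickey equations.** Let $L_y=[B,L]$, where $L$ and $B$ are monic scalar operators of coprime orders $p$ and $m\ge2$, without subleading terms. Theorem 1(i) applies with $C=L^{m+1}$, and $L$ is recovered from $C$ as its root.

For KdV we have $m=3$. The tau-function of a local holomorphic solution is entire by [11], and we find that its order is at most 3. This value is attained by the solution $u=-2x/(3y)$ of $4u_y=u_{xxx}+6uu_x$.

**Example 2. Other KP equations.** The matrix KP equation has $b=c=I$ and $(m,n)=(2,3)$. The first equations of the BKP and CKP hierarchies [2] are scalar equations (3) with $(m,n)=(3,5)$. In all these cases the solutions are meromorphic in the whole $x$-plane.

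**Example 3. Davey–Stewartson system.** Let $b=c=\mathrm{diag}(1,-1)$ and $Q=\begin{pmatrix}0&q\\ \tilde q&0\end{pmatrix}$, and put
$$B=b\,\partial+Q,\qquad C=b\,\partial^2+Q\,\partial+\tfrac12(Q_x+bQ_y)+\mathrm{diag}(f,g).$$
Then (3) becomes
$$q_t=\tfrac12(q_{xx}+q_{yy})+(f-g)q,\qquad -\tilde q_t=\tfrac12(\tilde q_{xx}+\tilde q_{yy})+(f-g)\tilde q,$$
$$2(\partial_x-\partial_y)f=(\partial_x+\partial_y)(q\tilde q),\qquad 2(\partial_x+\partial_y)g=(\partial_y-\partial_x)(q\tilde q).$$
The covector $dx+\mu\,dy+\nu\,dt$ is non-characteristic if $\mu\ne\pm1$ and $(1-\mu)^{-2}\ne-(1+\mu)^{-2}$, that is, if $\mu^4\ne1$. This is the classical condition for this system.

**Example 4. $N$-wave system.** Here $B=b\,\partial+[b,Q]$ and $C=c\,\partial+[c,Q]$, with distinct $b_a$. Corollary 1 applies whenever the numbers $(c_a-\nu)/(b_a-\mu)$ are defined and distinct.

### 3.5 String equations

**Proposition 3.** *Let $P=\partial^p+\frac p2u\,\partial^{p-2}+\cdots$ and $Q=\partial^q+\cdots$ be scalar operators of coprime orders $p,q\ge2$, holomorphic in a disc, with $[P,Q]=1$. Then their coefficients are meromorphic on $\mathbb C$. Moreover $u=2\partial^2\log\tau$ with an entire function $\tau$ satisfying*
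$$\log|\tau|\le M\big(1+|x|^{2(p+q)/(p+q-1)}\big).$$

*Proof.* Put $m=p+q\ge5$. The terms of orders $m-2$ and $m-3$ in $[P,Q]=1$ show that
$$Q=\partial^q+\gamma\,\partial^{q-1}+\big(\tfrac q2u+\text{const}\big)\partial^{q-2}+\cdots$$
with $\gamma$ constant. Since $[PQ,P]=-P$, the operators
$$B=PQ,\qquad C=e^{-(m+1)y}P^{m+1}$$
solve (3). Their orders $m$ and $p(m+1)$ are coprime. Conjugation by $e^{\gamma x/m}$ removes the subleading term of $B$, and then $u_{m-2}=\frac m2u+\text{const}$.

By Theorem 1(i), $PQ$ and $P^{m+1}$ have meromorphic coefficients. Hence so do $P$ and $Q$. The constant changes $\tau$ by a Gaussian factor, which does not affect (18). ∎

For $P=\partial^2+u$ and $Q=(P^{\nu+1/2})_+$, the integrated string equation is, up to scaling, the equation of order $2\nu$ of the first Painlevé hierarchy. Shimomura [14] proved that each of its meromorphic solutions has growth order at least $(2\nu+3)/(\nu+1)$, and conjectured equality. Proposition 3 with $p+q=2\nu+3$ gives the opposite inequality. Thus **every solution has order exactly $(2\nu+3)/(\nu+1)$**. For $\nu=1$ this is the known value $5/2$.

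### 3.6 Further generalization: convergence of tau-functions

We now let the higher times vary. Fix $m\ge2$ and put
$$\mathbf x=(t_1,\dots,t_{m-1}),\qquad T=1+\sum_{j<m}|t_j|^{m/(m-j)}.$$

**Lemma 3.** *Let $|A_{ij}|\le L^{i+j+2}(i!\,j!)^{1/m}$ with $L\ge1$. Then the series (7) at $\mathbf t=(\mathbf x,0,0,\dots)$ converges absolutely, uniformly in such $A$ and locally uniformly in $\mathbf x$. Moreover $\log|\tau_A|\le MT^2$, where $M$ depends only on $L$ and $m$.*

*Proof.* Put $\Xi(R)=\sum_{j<m}|t_j|R^j$ and $R_i=4L(i+1)^{1/m}$. For $|k|=R_i$ and $|l|=R_j$, the generating function in (5) has modulus at most $e^{m\Xi(R_i)+m\Xi(R_j)}$. So
$$|s_{(i|j)}|\le R_i^{-i}R_j^{-j}\,e^{m\Xi(R_i)+m\Xi(R_j)}.$$
Expand the determinants in (5) and (7), and use $d!\le\prod_\mu(i_\mu+1)$ and $d!\le\prod_\mu(j_\mu+1)$. The term of (7) with index $\lambda$ is then bounded by $\prod_\mu z_{i_\mu}z_{j_\mu}$, where
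$$z_i=(i+1)L\,4^{-i}e^{m\Xi(R_i)}.$$
Young's inequality gives $m\Xi(R_i)\le i/2+MT$. Hence $z_i\le e^{MT-i/6}$, and the sum is at most $\prod_i(1+z_i)^2\le e^{MT^2}$. ∎

**Theorem 3.** *Let $\tau$ be a formal KP tau-function with $\tau(0)=1$. Suppose that the power series $\tau(t_1,\dots,t_{m+1},0,\dots)$ converges near the origin. Then it converges for all $\mathbf x\in\mathbb C^{m-1}$ and all $(t_m,t_{m+1})$ in a fixed neighbourhood of zero, and there $\log|\tau|\le MT^2$.*

*Proof.* Write $y=t_m$ and $t=t_{m+1}$, and set the later times to zero. Let $w^0$, $S^0$ and $B_j$ correspond to $\tau$ as in Lemma 1. The operator $B_j$ involves only $w^0_1,\dots,w^0_{j-1}$, so it has convergent coefficients for $j\le m+1$.

Apply Propositions 1 and 2 to $B_m,B_{m+1}$ at $t_2=\dots=t_{m-1}=0$. We obtain $S=\sum_{j\ge 0} w_j\partial^{-j}$, the space $\mathcal W$ and its coordinates $A_{ij}(y,t)$. By Lemma 3, the function $\hat\tau=\tau_{A(y,t)}(\mathbf x,0,\dots)$ has all the properties asserted for $\tau$. It remains to compare the two.

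The operator $G=(S^0)^{-1}S=1+O(\partial^{-1})$ commutes with $\partial_y-\partial^m$. Let $X$ be any pseudodifferential operator with this property. We have $\operatorname{ord}[\partial^j,X]=\operatorname{ord}X_x+j-1$ and $[\partial^m,X]=X_y$. Therefore
$$\operatorname{ord}[\partial^j,X]\le\operatorname{ord}X-(m-j),\qquad 1\le j<m.\tag{21}$$
So we may extend $G$ to all of $\mathbf x$ by applying $\exp\sum_{j=2}^{m-1}t_j\operatorname{ad}\partial^j$. Then $\partial_{t_j}G=[\partial^j,G]$ for $j<m$.

Give $t_j$ the degree $m-j$, and write $G=1+\sum g_i\partial^{-i}$. By (21), $g_i$ is a polynomial in $\mathbf x$ of degree at most $i-1$, and $\operatorname{ord}G_x\le-m$.

Extend $S$ by the formula $S=S^0G$. Then $\partial_{t_j}S=B_jS-S\partial^j$ for $j<m$. Hence all Taylor coefficients in $\mathbf x$ of $Se^{\xi(\mathbf x,k)}$ are combinations of its $x$-derivatives at $\mathbf x=0$, and they lie in $\mathcal W$. By the uniqueness noted after Lemma 1, the symbol $w$ of $S$ is the one given by $\tau_{A(y,t)}$. On the other hand $\operatorname{ord}G_x\le-m$, so
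$$w=w^0\Big(1+\sum g_ik^{-i}\Big)+O(k^{-m}).$$

Take logarithms, and put $f=\log(\hat\tau/\tau)$. For $j<m$ we find that $p_j(-\tilde\partial)f$ is a polynomial in $\mathbf x$ of degree at most $j-1$. The operator $p_j(-\tilde\partial)$ is $-\partial_{t_j}/j$ plus products of derivatives in earlier times. By induction, $\partial_{t_j}f$ also has degree at most $j-1$.

So $f$ is a polynomial in $\mathbf x$ of degree at most $m-1$. Its coefficients are holomorphic near $y=t=0$, because $f$ is holomorphic near the origin. Thus $|f|\le MT$, and $\tau=\hat\tau e^{-f}$ has the stated properties. ∎

In particular, a tau-function with $\tau(0)=1$ which converges near the origin in every finite set of times is entire in every finite set of times. Letting $m\to\infty$ shows that its order is at most 2.

A tau-function $\tau(\mathbf t,\mathbf t^*)$ of the two-dimensional Toda lattice is a KP tau-function in each of its two sets of times [19].

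**Corollary 2.** *Let such a series, with $\tau(0,0)=1$, converge near the origin in $t_j,t_j^*$, $j\le m+1$, the other times being zero. Then it converges for all values of $t_j,t_j^*$ with $j<m$, and for the remaining four variables in a fixed neighbourhood of zero.*

*Proof.* The proofs above allow finitely many holomorphic parameters. They are treated like $t$: the exponent $\beta$ becomes a multi-index, and only the numerical constant $2m+3$ changes.

Apply Theorem 3 to $\tau(\mathbf t,\mathbf t^*)/\tau(0,\mathbf t^*)$, with the starred times as parameters. It shows that $\tau$ converges for all $\mathbf x$ when the other variables are small. By symmetry it converges for all $\mathbf x^*$ when the other variables are small. The domain of convergence of a power series is logarithmically convex, and the claim follows. ∎

**Example 5. Hypergeometric solutions.** Theorem 3 and Corollary 2 apply to (8) for every function $r$. Take $\mathbf t^*=(1,0,\dots)$.

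If $r(n)=O(|n|)$, as for ${}_pF_s$ with $p\le s+1$, the $A_{ij}$ grow at most geometrically. Then Lemma 3 applies with every $m$, and $\tau_r$ is entire in every finite set of times.

Now let $r(n)=(n+a_1)(n+a_2)$. The Cauchy identity gives
$$\tau_r\big((x,0,\dots),\mathbf t^*\big)=(1-x)^{-a_1a_2},$$
so the series converges for $|x|<1$ on the $x$-axis. But unless $-a_1a_2$ is a nonnegative integer, this function is not entire. By Theorem 2, the formal solution $u=2\partial_x^2\log\tau_r$ then converges in no neighbourhood of the origin in $(x,y,t)$.

## Conclusion

We have shown that holomorphy near a single point forces a solution of the KP equation to come from the Fredholm determinant (20), which is entire in $x$. The same construction proves the Painlevé property for all nondegenerate Zakharov–Shabat equations. It also shows that a convergent KP or Toda tau-function, hypergeometric or not, is entire in all but the last two of the times considered in each set.

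The Painlevé conjecture is often stated for all integrable equations, and in that generality it is not a precise statement. We have proved it for the class (2)–(4). For $m=1$ our extension theorem is local, and we have not determined the largest domain of meromorphy. Leading coefficients which are not diagonalizable are not treated here.

## References

1. M. Sato, Soliton equations as dynamical systems on infinite dimensional Grassmann manifolds, RIMS Kôkyûroku 439 (1981).
2. M. Jimbo, T. Miwa, Solitons and infinite dimensional Lie algebras, Publ. RIMS 19 (1983).
3. A. Yu. Orlov, D. M. Scherbin, Multivariate hypergeometric functions as tau functions of Toda lattice and Kadomtsev–Petviashvili equation, Physica D 152–153 (2001).
4. M. J. Ablowitz, A. Ramani, H. Segur, A connection between nonlinear evolution equations and ordinary differential equations of P-type I, J. Math. Phys. 21 (1980).
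5. J. Weiss, M. Tabor, G. Carnevale, The Painlevé property for partial differential equations, J. Math. Phys. 24 (1983).
6. R. S. Ward, The Painlevé property for the self-dual gauge-field equations, Phys. Lett. A 102 (1984).
7. J. B. McLeod, P. J. Olver, The connection between partial differential equations soluble by inverse scattering and ordinary differential equations of Painlevé type, SIAM J. Math. Anal. 14 (1983).
8. G. Segal, G. Wilson, Loop groups and equations of KdV type, Publ. Math. IHÉS 61 (1985).
9. T. Miwa, Painlevé property of monodromy preserving deformation equations and the analyticity of τ functions, Publ. RIMS 17 (1981).
10. A. V. Domrin, Meromorphic extension of solutions of soliton equations, Izv. Math. 74 (2010).
11. A. V. Domrin, Tau functions of solutions of soliton equations, Izv. Math. 85 (2021).
12. A. V. Domrin, B. I. Suleimanov, M. A. Shumkin, Global meromorphy of solutions of the Painlevé equations and their hierarchies, Proc. Steklov Inst. Math. 311 (2020).
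13. V. E. Zakharov, A. B. Shabat, A scheme for integrating the nonlinear equations of mathematical physics by the method of the inverse scattering problem I, Funct. Anal. Appl. 8 (1974).
14. S. Shimomura, Poles and α-points of meromorphic solutions of the first Painlevé hierarchy, Publ. RIMS 40 (2004).
15. L. Boutet de Monvel, P. Krée, Pseudo-differential operators and Gevrey classes, Ann. Inst. Fourier 17 (1967).
16. I. G. Macdonald, *Symmetric Functions and Hall Polynomials*, 2nd ed., Oxford, 1995.
17. K. Takasaki, Geometry of universal Grassmann manifold from algebraic point of view, Rev. Math. Phys. 1 (1989).
18. B. Simon, *Trace Ideals and Their Applications*, 2nd ed., AMS, 2005.
19. K. Ueno, K. Takasaki, Toda lattice hierarchy, Adv. Stud. Pure Math. 4 (1984).
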